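\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\title{Subordination and signings of graphs:\\
an asymptotic Bilu--Linial theorem for the whole spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finite graph of maximum degree $\Delta$ has a signing
whose eigenvalues all lie within $O(\Delta^{1/2-1/200})$ of the spectrum of
the universal covering tree. Nothing is assumed about girth, regularity or
the number of vertices, and potentials and matrix weights are allowed. In
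particular, the signing conjecture of Bilu and Linial holds asymptotically in
the degree, and interior spectral gaps can be preserved as well. The proof
uses an analytic subordination function: its derivative supplies a weight that
rules out stray eigenvectors. We also obtain a form of strong asymptotic
freeness with no condition on the dimension.
\end{abstract}

\bigskip

A signing of a graph attaches a sign to each edge. The eigenvalues of the
signed adjacency matrix $A_\sigma$ are the new eigenvalues of the
corresponding two-fold cover, so good signings produce good expanders. Bilu
and Linial \cite{BL} conjectured that every $\Delta$-regular graph has a
signing with $\|A_\sigma\|\le2\sqrt{\Delta-1}$, the norm of the
$\Delta$-regular tree, and they proved the bound
$O(\sqrt{\Delta\log^3\Delta})$. Marcus, Spielman and Srivastava \cite{MSS}
obtained the conjectured value for the \emph{largest} eigenvalue, which
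settles the bipartite case. Interlacing theorems for several matrices, such
as \cite{RS}, lead to two-sided bounds of order $\sqrt\Delta$, with a
constant larger than $2$. These arguments concern the outer edges of the
spectrum. The cover of an irregular graph usually has interior gaps too, and
one would like a signing to respect them.

The two-sided results with the sharp constant that we know of all restrict
the problem. Random signs work if short cycles are scarce \cite{MOP}, or if
$\Delta$ is large compared with a power of the logarithm of the number $n$
of vertices \cite{BH,BBH,BrH}. In the second regime the gaps are preserved,
and there are deterministic algorithms \cite{WLZ}. The gaps are also
preserved by covers with a very large number of sheets \cite{BC,OW}. For
random signs some restriction is unavoidable: in a union of sufficiently many
cliques, one clique will receive only positive signs.

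This paper removes the restrictions. We show (Theorem \ref{main}) that every
graph of maximum degree $\Delta$ has a signing with
$$\spec(A_\sigma)\subseteq\spec(\widetilde A)+C\Delta^{1/2-1/200}[-1,1],$$
where $\widetilde A$ is the adjacency operator of the universal cover. Hence
$\|A_\sigma\|\le(2+o(1))\sqrt\Delta$ as $\Delta\to\infty$, uniformly over all
graphs. We do not obtain the exact bound $2\sqrt{\Delta-1}$, the exponent
$1/200$ is not optimized, and the proof gives no efficient algorithm.

Our argument has a parallel in an idea of Belinschi and Shlyakhtenko \cite{BS}. They
extend the subordination functions of free convolution to the algebra
$\mathbb C+\mathbb C\hbar$, $\hbar^2=0$, and find that the infinitesimal
(type $B$) part of a law is transported by $f\mapsto(f\circ\omega)\omega'$.
Shlyakhtenko \cite{Sh} later observed that outlying eigenvalues belong to
this infinitesimal part. In this language, an eigenvector in
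a gap should give a positive solution of the homogeneous type $B$ equation,
and pairing that solution with $\omega'$ shows that it vanishes. This pairing
does not involve $n$.

The work lies in finding signs for which \emph{every} such eigenvector obeys
the equation. We apply the results of \cite{BBH,BrH} to balls, whose size is
bounded in terms of $\Delta$, and pass to the whole graph by the local lemma
over connected sets, as in \cite{BL}. This passage needs a new
dimension-free estimate, Proposition \ref{paving}. Its proof borrows the
Gaussian smoothing used in the PAC-Bayesian method \cite{AC,Ol}.

There are five sections. Section 1 fixes the notation and quotes the known
results we need. Section 2 treats subordination in a gap. Section 3
contains the dimension-free estimates, Section 4 proves the main theorem, and
Section 5 gives applications.

\section{Notations and preliminary results}

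Let $\Gamma$ be a finite simple graph with vertex set $V$ and degrees at most
$\Delta$. We write $u\sim w$ for adjacency and $N(u)$ for the set of
neighbours of $u$.

\begin{definition}
A Jacobi matrix of block size $k$ on $\Gamma$ is a selfadjoint operator $J$
on $\ell^2(V)\otimes\mathbb C^k$ whose blocks satisfy
$\|J_{uu}\|\le\sqrt\Delta$, $\|J_{uw}\|\le1$ for $u\sim w$, and $J_{uw}=0$
otherwise. For a signing $\sigma$, the matrix $J_\sigma$ is obtained by
multiplying $J_{uw}$ and $J_{wu}$ by the sign $\sigma_{uw}$ of the edge $uw$.
We denote by $\widetilde J$ the lift of $J$ to the universal cover of
$\Gamma$, taken componentwise.
\end{definition}

Replacing complex numbers by real $2\times2$ matrices doubles $k$ and changes
none of these spectra, so we assume that $J$ is real. The letter $C$ denotes
constants depending only on $k$. \emph{Until Theorem \ref{main}, $\Delta$ is
assumed to be larger than such a constant.} We fix
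$$K=\Delta^{1/200},\qquad v=\Delta^{-1/2}=K^{-100},\qquad
r=2\lceil K^{20}\rceil,\qquad D=\Delta^{11r},\qquad t=K^{21}.$$
A ball of radius $10r$ has at most $D$ vertices, and
$\log D=O(K^{20}\log\Delta)=o(t)$.

Put $T=v\widetilde J$ and $H=vJ_\sigma=H_0+B$, where $H_0$ is block diagonal,
$B_{uu}=0$ and $B_{uw}=\sigma_{uw}a_{uw}$. Thus $\|H_0\|\le1$ and
$\|a_{uw}\|\le v$. Probabilities refer to independent uniform signs. The
block column $b_u=(\sigma_{uw}a_{wu})_{w\sim u}$ has norm at most $1$. For a
block diagonal matrix $x=(x_u)$, set
$$\eta(x)_u=\sum_{w\sim u}a_{uw}x_wa_{wu}.$$
This is a positive map of norm at most $1$. For $\Lambda\subseteq V$, the
symbols $B_\Lambda$ and $\eta_\Lambda$ refer to the induced subgraph. A
vector norm is written $|\cdot|$.

Write $B_\Lambda=\sum_e\sigma_eZ_e$, with one term for each edge inside
$\Lambda$. The \emph{free model} of $B_\Lambda$ is
$\mathbf B_\Lambda=\ell+\ell^*$, where $\ell=\sum_eZ_e\otimes\ell_e$ and the
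$\ell_e$ are creation operators on the full Fock space. Note that
$\ell^*x\ell=\eta_\Lambda(x)$ for block diagonal $x$. Let $\mathsf E$ be the
vacuum expectation onto matrices. If $\zeta$ is block diagonal and
$\Im\zeta>0$, then $\mathsf E(\zeta-\mathbf B_\Lambda)^{-1}$ is the unique
block diagonal solution of
\begin{equation}\label{dyson}
x^{-1}=\zeta-\eta_\Lambda(x),\qquad\Im x<0;
\end{equation}
see \cite{HRS}. The next statement combines \cite[Theorem 2.1]{BBH} and
\cite[Theorem 2.6]{BrH}. In our case the matrix variance is at most $1$, the
covariance parameters are at most $Cv$, and $\|Z_e\|\le v$, so each error
term in those theorems is at most $Cv^{1/3}t$.

\begin{theorem}\label{known}
Let $|\Lambda|\le D$ and let $A$ be a deterministic symmetric matrix. With
probability at least $1-(kD+1)e^{-t}$,
$$\spec(A-B_\Lambda)\subseteq\spec(A-\mathbf B_\Lambda)+Cv^{1/3}t\,[-1,1].$$
\end{theorem}

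We use the Hanson--Wright inequality \cite{RV} in the following form. If $Q$
is a complex matrix independent of $b_u$, then with probability at least
$1-Ce^{-t}$,
\begin{equation}\label{hw}
\Big\|b_u^TQb_u-\sum_{w\sim u}a_{uw}Q_{ww}a_{wu}\Big\|\le Cvt\|Q\|.
\end{equation}
Indeed, each entry of $b_u^TQb_u$ is a quadratic form in the signs at $u$,
whose matrix has Hilbert--Schmidt norm at most $v\|Q\|$. Finally we recall
\cite[Lemma 3.3]{BL}.

\begin{lemma}\label{bl}
Let $Z$ be a real symmetric matrix with zero diagonal and absolute row sums
at most $\rho$, and let $0<\alpha\le\rho$. If
$|1_S^TZ1_{S'}|\le\alpha\sqrt{|S||S'|}$ for all disjoint sets $S,S'$, then
$\|Z\|\le C\alpha(1+\log(\rho/\alpha))$.
\end{lemma}

\section{Subordination in a spectral gap}

\subsection{The derivative of the subordination function.}
All that we need to know about a gap is contained in the following object,
which does not depend on the signs.

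\begin{definition}
A certificate at $E\in\mathbb R$ is a pair $(g,F)$ of real symmetric block
diagonal matrices, with $g$ invertible, such that for $h=gFg$
$$\|g\|\le K,\qquad\|E-H_0-\eta(g)-g^{-1}\|\le K^{-97},\qquad
0\le h\le K^2,\qquad\tfrac12+\eta(h)\le F\le2K^2.$$
\end{definition}

\begin{prop}\label{cert}
Let $g_u(z)=\int(z-x)^{-1}d\mu_u(x)$ for $u\in V$, where $\mu_u$ is a measure
of total mass $1$, with values in the real positive semidefinite $k\times k$
matrices, which vanishes on $(E-1/K,E+1/K)$. Suppose that for
$|z-E|\le1/(2K)$ the inverse $\omega(z)=g(z)^{-1}$ exists and satisfies
\begin{equation}\label{sub}
\|z-H_0-\eta(g(z))-\omega(z)\|\le8K^2v.
\end{equation}
Then $(g(E),\omega'(E))$ is a certificate at $E$. Such measures exist
whenever $\dist(E,\spec T)\ge1/K$.
\end{prop}

\begin{proof}
With $F=\omega'(E)$ we have $h=-g'(E)=\int(E-x)^{-2}d\mu(x)$, so
$0\le h\le K^2$. Also $\|g(E)\|\le K$. Cauchy's estimate applied to
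\eqref{sub} gives $\|F-1-\eta(h)\|\le16K^3v\le\frac12$. This proves the first
claim.

For the second, let $P=(z-T)^{-1}$ and $g_u=P_{uu}$, where we identify
vertices with lifts. On our disc $\|P\|\le2K$. Deleting an edge $e=uw$ of the
tree changes $T$ by at most $v$ in norm, so the new resolvent $P^e$ has
$\|P^e\|\le4K$ and $\|P^e-P\|\le8K^2v$. Since $P^e_{wu}=0$, the resolvent
identity gives $P_{wu}=P^e_{ww}a_{wu}g_u$. The $(u,u)$ block of $(z-T)P=1$
now reads
$$\Big(z-(H_0)_u-\sum_{w\sim u}a_{uw}P^{uw}_{ww}a_{wu}\Big)g_u=1,$$
and \eqref{sub} follows.
\end{proof}

\begin{remark}\label{idea}
{\rm This remark is an analogy only. The certificate records the two
coordinates of $\omega(E+\hbar)=\omega(E)+\hbar\omega'(E)$. Following
\cite{BS}, read the equation $\omega=z-H_0-\eta(g)$ over dual numbers, with
$z+\hbar\dot z$ and $g+\hbar\dot g$ in place of $z$ and $g$. Its second
coordinate is
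$$\dot g=g\,(\eta(\dot g)-\dot z)\,g.$$
An outlier is a pole of $\dot g$ in a gap, and its residue $x\ge0$ solves
$x=g\eta(x)g$. Then $\Tr Fx=\Tr\eta(h)x$, so $x=0$. In Section 4 we carry out
this argument for $x_u=\psi_u\psi_u^T$, where $\psi$ is an eigenvector of
$H$.}
\end{remark}

\subsection{Finite pieces of the graph.}

\begin{lemma}\label{piece}
Let $(g,F)$ be a certificate, let $|\Lambda|\le D$, and consider the matrix
$L_\Lambda=g^{-1}+\eta_\Lambda(g)-B_\Lambda$ indexed by $\Lambda$. With
probability at least $1-D^{-20}$,
$$\|L_\Lambda^{-1}\|\le CK^7\qquad\text{and}\qquad
\max_{u\in\Lambda}\|(L_\Lambda^{-1})_{uu}-g_u\|\le CK^{-16}.$$
\end{lemma}

\begin{proof}
We factor the free model, as in Lehner's work \cite{Le}:
$$\mathbf L=g^{-1}+\eta_\Lambda(g)-\ell-\ell^*=(1-\ell^*g)\,g^{-1}(1-g\ell).$$
By the definition of a certificate,
$$\|F^{1/2}g\ell F^{-1/2}\|^2=\|F^{-1/2}\eta_\Lambda(h)F^{-1/2}\|
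\le1-\frac1{4K^2}.$$
Hence $\|(1-g\ell)^{-1}\|\le16K^3$ and $\|\mathbf L^{-1}\|\le256K^7$. Since
$\ell^*$ kills the vacuum, $\mathsf E\mathbf L^{-1}=g$. As
$v^{1/3}t\le K^{-12}$, Theorem \ref{known} gives the first bound.

For the second we use the comparison trick of \cite{HT}. Let
$\varepsilon=K^{-30}$, let $G=(L_\Lambda+i\varepsilon)^{-1}$, and let
$\hat g$ be the block diagonal part of $G$. Denote by $G^{(u)}$ the analogous
resolvent with the vertex $u$ deleted, extended by zero. It is independent of
$b_u$, and Schur's formula gives
$$\hat g_u^{-1}=g_u^{-1}+\eta_\Lambda(g)_u+i\varepsilon-b_u^TG^{(u)}b_u.$$
The difference $G-G^{(u)}$ has rank at most $k$ and norm at most
$2/\varepsilon$, so $\sum_w\|G_{ww}-G^{(u)}_{ww}\|\le2k/\varepsilon$. By
\eqref{hw}, outside an event of probability $CDe^{-t}$, the matrix $\hat g$
solves \eqref{dyson} with
$$\zeta=g^{-1}+\eta_\Lambda(g)+i\varepsilon+\rho,\qquad
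\|\rho\|\le Cvt/\varepsilon\le\varepsilon/2.$$
By uniqueness, $\hat g=\mathsf E(\mathbf L+i\varepsilon+\rho)^{-1}$, whence
$\|\hat g-g\|\le C\varepsilon K^{14}$. The first bound also gives
$\|G-L_\Lambda^{-1}\|\le C\varepsilon K^{14}$. The total failure probability
is at most $CDe^{-t}\le D^{-20}$.
\end{proof}

\section{Some estimates which do not depend on the dimension}

\subsection{Rare families of events.}

\begin{definition}
A cluster is a nonempty set $I\subseteq V$ which is connected in the graph
joining vertices at distance at most $10r$. A family of events
$(\mathcal B_I)$ indexed by the clusters is rare if
$\mathbb P(\mathcal B_I)\le D^{-12|I|}$ and $\mathcal B_I$ depends only on
the signs of edges with both ends within distance $5r$ of $I$.
\end{definition}

Events that we leave unspecified are empty.

\begin{lemma}\label{lll}
Given at most $D$ rare families, some signing avoids all their events.
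\end{lemma}

\begin{proof}
Merge the events with the same index, so that
$\mathbb P(\mathcal B_I)\le D^{-11|I|}$, and put $x_I=D^{-9|I|}$. The event
$\mathcal B_I$ can share a sign with $\mathcal B_{I'}$ only if $I'$ meets the
$10r$-neighbourhood of $I$, which has at most $D|I|$ vertices. A vertex lies
in at most $D^{2j}$ clusters of size $j$. Summing over these $I'$ gives
$\sum x_{I'}\le D|I|\sum_{j\ge1}D^{-7j}\le|I|/2$. Therefore
$$x_I\prod_{I'}(1-x_{I'})\ge x_Ie^{-|I|}\ge\mathbb P(\mathcal B_I),$$
and the general Lov\'asz local lemma \cite[Lemma 5.1.1]{AS} applies.
\end{proof}

Partition $V$ greedily into at most $\Delta^2+1$ \emph{classes}, so that
distinct vertices of one class are at distance at least $3$. For a class $U$
put $O=V\setminus U$. The sets $N(u)$, $u\in U$, are disjoint subsets of $O$.
Let $X$ be the $O\times U$ part of $B$. Its block columns are the $b_u$, so
$\|X\|\le1$.

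We call a real matrix $Y$ indexed by $O$ \emph{local} if $Y_{ww'}=0$ for
$\dist(w,w')>r$, and $Y_{ww'}$ is a function of the signs of those edges
inside $O$ that lie within distance $r$ of $w$. A real polynomial of degree
at most $r$ in the $O\times O$ part of $H$ is local.

\subsection{Two applications of the lemma of Bilu and Linial.}

\begin{lemma}\label{flat}
{\rm(a)} Outside one rare family, $\|H\|\le K^{11}/4$.

{\rm(b)} Let $U$ be a class and let $W$ be local and symmetric. Outside one
rare family the following holds: if $\|W\|\le K^{30}$, then the matrix $Z$
obtained from $X^TWX$ by deleting the diagonal blocks has
$\|Z\|\le K^{-37}$.
\end{lemma}

\begin{proof}
Consider first any symmetric block matrix $Z$ of range at most $10r$ with
zero diagonal blocks. Let $Z^{ij}$ be the scalar matrix formed by the $(i,j)$
entries of its blocks. Suppose that
\begin{equation}\label{sets}
|1_S^TZ^{ij}1_{S'}|\le\alpha\sqrt{|S||S'|}
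\end{equation}
for all $i,j$ and all disjoint $S,S'$ whose union is a cluster and which
satisfy $|S|\ge|S'|$. By symmetry the last condition can be dropped. By
splitting $S\cup S'$ into maximal clusters and using Cauchy--Schwarz,
\eqref{sets} extends to all disjoint pairs. By averaging over a random
bipartition of $V$, it extends with $4\alpha$ to all pairs. Lemma \ref{bl},
applied to the symmetric dilation of each $Z^{ij}$, gives
$\|Z\|\le C\alpha(1+\log(\rho/\alpha))$, provided that $\rho\ge4\alpha$
bounds the absolute row sums of the $Z^{ij}$.

(a) Take $Z=B$ and $\alpha=10\sqrt{\log D}$. The sum $1_S^TB^{ij}1_{S'}$ has
variance at most $|S'|$. By Hoeffding's inequality, \eqref{sets} fails with
probability at most $2D^{-50|S|}\le2D^{-25|I|}$, where $I=S\cup S'$. There
are at most $k^22^{|I|}$ choices of $i,j,S,S'$ for a given $I$, so these
failures form a rare family. With $\rho=\sqrt\Delta$ we obtain
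$\|B\|\le CK^{10}\log^{3/2}\Delta$.

(b) For disjoint $S,S'\subseteq U$, the vector $y=WX(1_{S'}\otimes e_j)$ does
not depend on the signs at $S$, and
$$1_S^TZ^{ij}1_{S'}=\sum_{u\in S}\sum_{w\sim u}\sigma_{uw}
\langle a_{wu}e_i,y_w\rangle.$$
The sets $N(u)$ are disjoint, so the conditional variance is at most
$v^2|y|^2$. As in (a), the events that this sum exceeds
$10v|y|\sqrt{|S|\log D}$ in absolute value, for some $i,j$ and some partition
of $I$ with $|S|\ge|S'|$, form a rare family. If none occurs and
$\|W\|\le K^{30}$, then $|y|\le K^{30}\sqrt{|S'|}$ and \eqref{sets} holds
with $\alpha=K^{-59}$. Taking $\rho=DK^{30}$ gives
$\|Z\|\le CK^{-59}\log D\le K^{-37}$.
\end{proof}

\subsection{Quadratic forms on a delocalized subspace.}
A sum of independent centered forms on disjoint blocks need not be small in
norm. The next result says that it can be made small on the range of a local
matrix with small rows.

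\begin{prop}\label{paving}
Let $U$ be a class and let $Y$ be local. For $u\in U$, let $\zeta_u$ be a
quadratic form on $\mathbb R^{N(u)}\otimes\mathbb R^k$, depending only on the
signs at $u$, such that $|\zeta_u(y)|\le|y|^2$ and $\mathbb E\zeta_u(y)=0$.
Write $x^u$ for the restriction of $Yx$ to $N(u)$. Outside one rare family
the following holds. If $\|Y\|\le1$, and all rows of $Y$ belonging to
$\bigcup_{u\in U}N(u)$ have Euclidean norm at most $\Delta^{-10}$, then
$$\sum_{u\in U}\zeta_u(x^u)\le C\Delta^{-4}(\log D)\,|x|^2
\qquad\text{for all }x.$$
\end{prop}

\begin{proof}
Put $\delta=\Delta^{-4}$. Let $\chi$ be the tent function of height $1$
supported on $[1,2]$, and set $\xi_u(y)=\zeta_u(y)\chi(|y|)$. Then $\xi_u$ is
$C$-Lipschitz and $|\xi_u(y)|\le4\cdot1_{[1,2]}(|y|)$. Let $\iota_u(x)$ be
the indicator of $\frac12\le|x^u|\le3$.

\emph{Step 1: the events.} For a cluster $I\subseteq U$, let $I'$ consist of
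the vertices of $U$ within distance $2r+2$ of $I$, and $I''$ of the vertices
of $O$ within distance $3r+3$. Both sets have at most $D|I|$ elements. The
function
$$\Phi(x)=\sum_{u\in I'}\big(\delta\,\xi_u(x^u)-8\delta^21_{[1,2]}(|x^u|)\big)$$
depends on $x$ only through its restriction $x_I$ to $I''$. Conditioning on
the signs inside $O$ and using Hoeffding's lemma, we get
$\mathbb Ee^{\Phi(x)}\le1$ for each fixed $x$. Let $\gamma$ be an auxiliary
centered Gaussian vector on $I''$, with independent coordinates of variance
$\delta^{-2}$. By Markov's inequality, the events
$$\mathcal B_I=\{\mathbb E_\gamma e^{\Phi(\gamma)}>D^{12|I|}\}$$
form a rare family. From now on we assume that none of them occurs and that
$Y$ satisfies the two hypotheses.

\emph{Step 2: one cluster.} The relative entropy of $x_I+\gamma$ with respect
to $\gamma$ is $\delta^2|x_I|^2/2$. The Gibbs variational inequality
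therefore gives, for every $x$,
$$\mathbb E_\gamma\Phi(x+\gamma)\le\tfrac12\delta^2|x_I|^2+12|I|\log D.$$
Each coordinate of $\gamma^u$ has standard deviation at most $\Delta^{-6}$.
There are at most $k\Delta$ of them, so $|\gamma^u|>\delta$ with probability
at most $2k\Delta e^{-\Delta^2/2}\le1/D$. When $|\gamma^u|\le\delta$, the
$u$th term of $\Phi(x+\gamma)$ is at least
$\delta\xi_u(x^u)-C\delta^2\iota_u(x)$. It is always at least
$\delta\xi_u(x^u)-C\delta$. Hence
\begin{equation}\label{one}
\sum_{u\in I'}\xi_u(x^u)\le C\delta\sum_{u\in I'}\iota_u(x)
+\delta|x_I|^2+C\delta^{-1}|I|\log D.
\end{equation}

\emph{Step 3: one scale.} Let $c(s)=\min(s^2,D^2)\,1_{\{s\ge1/D\}}$. We claim
that for every $x$
\begin{equation}\label{scale}
\sum_{u\in U}\xi_u(x^u)\le
C\delta\Big(\sum_{u\in U}\iota_u(x)+\sum_{w\in O}c(|x_w|)\Big).
\end{equation}
Call $u$ \emph{active} if $1\le|x^u|\le2$; only active vertices contribute to
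the left side. Call an active $u$ \emph{spoiled} if some $w$ with $|x_w|>D$
lies within distance $3r+3$ of it. Each such $w$ spoils at most $D$ vertices,
and their total contribution is at most $4D\le\delta c(|x_w|)$.

Among the unspoiled active vertices choose a maximal set with mutual
distances larger than $2r+2$, and split it into maximal clusters $I$. The
sets $I'$ are disjoint and cover all unspoiled active vertices. The sets
$I''$ are disjoint and contain no $w$ with $|x_w|>D$.

For $u\in I$, the vector $x^u$ depends only on the part of $x$ in the ball of
radius $r+1$ about $u$. Since $|x^u|\ge1$ and the rows of $Y$ are small, that
part has squared norm at least $\Delta^{20}/(k\Delta)\ge\Delta^{18}$. These
balls are disjoint, so
$$|I|\le\Delta^{-18}|x_I|^2.$$
The last term of \eqref{one} is thus at most $\delta|x_I|^2$. Moreover, the
$w\in I''$ with $|x_w|<1/D$ contribute at most $|I|/D\le|x_I|^2/2$ to
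$|x_I|^2$. Consequently $|x_I|^2\le2\sum_{w\in I''}c(|x_w|)$. Summing
\eqref{one} over the clusters proves \eqref{scale}.

\emph{Step 4: all scales.} Apply \eqref{scale} to $x/s$ and integrate against
$s\,ds$ over $(0,\infty)$. With $\kappa=\int\chi(s)s^{-1}ds>0$, we have
$$\int\xi_u(x^u/s)\,s\,ds=\kappa\zeta_u(x^u),\qquad
\int\iota_u(x/s)\,s\,ds\le2|x^u|^2,$$
$$\int c(|x_w|/s)\,s\,ds=(\tfrac12+2\log D)|x_w|^2.$$
Since $\sum_u|x^u|^2\le|Yx|^2\le|x|^2$, the proposition follows.
\end{proof}

\section{Signings without outliers}

\begin{prop}\label{core}
There is a signing for which $H$ has no eigenvalue within $\Delta^{-2}$ of
any point $E\in\Delta^{-2}\mathbb Z$ that admits a certificate.
\end{prop}

\begin{proof}
Put $R=K^{11}$. We shall arrange that $\|H\|\le R/4$, so only the points with
$|E|\le R/2$ matter. Fix a certificate for each of them that has one.

\emph{Step 1: two polynomials.} Let $\beta=K^{-8}$, let $\mathsf T$ be the
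Chebyshev polynomial of degree $r/2$, and define
$$f(x)=\mathsf T\Big(\frac{R^2+\beta^2-2x^2}{R^2-\beta^2}\Big)\Big/
\mathsf T\Big(\frac{R^2+\beta^2}{R^2-\beta^2}\Big),\qquad
q(x)=\frac{1-f(x)}x.$$
Then $f(0)=1$ and $|f|\le1$ on $[-R,R]$. By Markov's inequality for
polynomials, $|q|\le r^2/R\le K^{30}$ on that interval. For
$\beta\le|x|\le R$ we have
\begin{equation}\label{cheb}
|f(x)|\le2e^{-r\beta/R}\le2e^{-2K}\le\Delta^{-10},\qquad
|q(x)-1/x|\le\Delta^{-9}.
\end{equation}
For an energy $E$ and a class $U$, let $M$ be the $O\times O$ part of $E-H$,
and put $Y=f(M)$ and $W=q(M)$. Both are local, and $1=Y+WM$.

\emph{Step 2: balls.} For $u\in U$, let $\Lambda^+$ be the ball of radius
$2r$ about $u$, and let $\Lambda=\Lambda^+\setminus U$. Define $M_u$ by
restricting $E-H$ to $\Lambda$ and subtracting
$\sum_{w'\notin\Lambda^+}a_{ww'}g_{w'}a_{w'w}$ from the diagonal block at
each $w$. This correction has norm at most $K$ and is supported on the
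boundary sphere. Every vertex has at most one neighbour in $U$, so the
certificate gives
$$\|M_u-L_\Lambda\|\le K^{-97}+Kv^2\le2K^{-97}.$$
The matrix $M_u$ is independent of $b_u$. By Lemma \ref{piece} and
\eqref{hw}, with probability at least $1-D^{-12}$,
\begin{equation}\label{ball}
\|M_u^{-1}\|\le K^8,\qquad\|b_u^TM_u^{-1}b_u-\eta(g)_u\|\le CK^{-16}.
\end{equation}
The failures of \eqref{ball}, indexed by the clusters $\{u\}$, form a rare
family.

\emph{Step 3: the signing.} For each pair $(E,U)$ take three rare families:
that of Step 2, that of Lemma \ref{flat}(b), and that of Proposition
\ref{paving} for the forms
$$\zeta_u(y)=K^{-2}\Big(|h_u^{1/2}b_u^Ty|^2
-\sum_{w\sim u}|h_u^{1/2}a_{uw}y_w|^2\Big).$$
These forms are centered, and both terms in the bracket lie in
$[0,K^2|y|^2]$. Add the family of Lemma \ref{flat}(a). There are fewer than
$D$ families in all, so Lemma \ref{lll} gives a signing that avoids them.

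For this signing $\|M\|\le R$ and $\|M_u\|\le R$, so $\|Y\|\le1$ and
$\|W\|\le K^{30}$. Polynomials of degree at most $r$ in $M$ and in $M_u$
agree on vectors supported in $N(u)$. Hence \eqref{cheb} and \eqref{ball}
show that the rows of $Y$ belonging to $N(u)$ have norm at most
$\Delta^{-10}$, and that $\|b_u^TWb_u-\eta(g)_u\|\le CK^{-16}$. Together with
Lemma \ref{flat}(b) and the certificate, the second fact gives the following
estimate for matrices indexed by $U$:
\begin{equation}\label{gram}
\|E-H_0-X^TWX-g^{-1}\|\le K^{-15}.
\end{equation}
Introduce the seminorm
$$\|y\|_U^2=\sum_{u\in U}\sum_{w\sim u}|h_u^{1/2}a_{uw}y_w|^2,$$
and note that $\|y\|_U\le Kv|y|$. Proposition \ref{paving} applies, and since
$CK^2\log D\le\Delta$ it gives
\begin{equation}\label{energy}
|h^{1/2}X^TYx|\le\|Yx\|_U+\Delta^{-3/2}|x|\qquad\text{for all }x.
\end{equation}

\emph{Step 4: an eigenvector satisfies the type $B$ inequality.} Suppose that
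$\psi$ is a real unit eigenvector of $H$ for which $\theta=(E-H)\psi$ has
norm at most $\Delta^{-2}$. For each class $U$,
$$M\psi_O=X\psi_U+\theta_O,\qquad(E-H_0)\psi_U=X^T\psi_O+\theta_U.$$
Put $\phi=Y\psi_O$. From $1=Y+WM$ we get
\begin{equation}\label{split}
\psi_O=\phi+WX\psi_U+W\theta_O,
\end{equation}
and therefore
$$(E-H_0-X^TWX)\psi_U=X^T\phi+X^TW\theta_O+\theta_U.$$
Multiply by $F^{1/2}g$, whose norm is $\|h\|^{1/2}\le K$, and use
\eqref{gram}:
$$|F^{1/2}\psi_U|\le|h^{1/2}X^T\phi|+K^{-14}|\psi_U|+2K^{31}\Delta^{-2}.$$
By \eqref{split}, $\|\phi\|_U\le\|\psi\|_U+K^{31}v(|\psi_U|+\Delta^{-2})$.
Combining these bounds with \eqref{energy} yields
$$|F^{1/2}\psi_U|\le\|\psi\|_U+2K^{-14}|\psi_U|+2\Delta^{-3/2}.$$

Now take the $\ell^2$ norm over the at most $\Delta^2+1$ classes. Since
$\sum_U\|\psi\|_U^2=\langle\psi,\eta(h)\psi\rangle$, we obtain
$$\langle\psi,F\psi\rangle^{1/2}\le
\langle\psi,\eta(h)\psi\rangle^{1/2}+3K^{-14}.$$
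But $\frac12+\eta(h)\le F\le2K^2$ forces the first square root to exceed the
second by at least $1/(6K)$. This contradiction completes the proof.
\end{proof}

\begin{theorem}\label{main}
For each $k$ there is a constant $C$ with the following property. For every
$\Delta\ge1$, every finite simple graph with degrees at most $\Delta$, and
every Jacobi matrix $J$ of block size $k$ on it, there is a signing $\sigma$
such that
$$\spec(J_\sigma)\subseteq\spec(\widetilde J)+C\Delta^{1/2-1/200}[-1,1].$$
\end{theorem}

\begin{proof}
For bounded $\Delta$ this is trivial, because both operators have norm at
most $2\Delta$. For large $\Delta$, take the signing of Proposition
\ref{core}. Suppose that an eigenvalue of $H$ were at distance at least $2/K$
from $\spec T$. The nearest point of $\Delta^{-2}\mathbb Z$ would then admit
a certificate, by Proposition \ref{cert}, which is impossible. It remains to
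multiply by $\sqrt\Delta$.
\end{proof}

\section{Some applications}

\subsection{Two-fold covers.}
A tree with degrees at most $\Delta\ge2$ has norm at most $2\sqrt{\Delta-1}$.
The case $k=1$ of Theorem \ref{main} therefore gives the asymptotic form of
the Bilu--Linial conjecture.

\begin{corollary}
Every finite simple graph with degrees at most $\Delta$ has a signing with
$$\|A_\sigma\|\le2\sqrt{\Delta-1}+C\Delta^{1/2-1/200}.$$
\end{corollary}

The theorem can be iterated, because finite covers have the same universal
cover. So every graph is the base of an infinite tower of two-fold covers in
which all new eigenvalues lie within $C\Delta^{1/2-1/200}$ of
$\spec(\widetilde A)$. The simplest interior gap occurs for biregular graphs,
where we obtain a bound on the \emph{smallest} singular value as well.

\begin{corollary}
Let $X$ be the biadjacency matrix of a bipartite graph with row sums $\Delta$
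and column sums $p$, where $2\le p\le\Delta$. There is a signing for which
all eigenvalues of $X_\sigma X_\sigma^T$ lie within $C\Delta^{1-1/200}$ of
$$\big[(\sqrt{\Delta-1}-\sqrt{p-1})^2,\ (\sqrt{\Delta-1}+\sqrt{p-1})^2\big].$$
\end{corollary}

\begin{proof}
We may assume that $\Delta$ is large. Apply Theorem \ref{main} to
$$J=\begin{pmatrix}\sqrt\Delta&X\\X^T&-\sqrt\Delta\end{pmatrix}.$$
The positive spectrum of $J_\sigma$ is
$\{\sqrt{\Delta+s}:s\in\spec(X_\sigma X_\sigma^T)\}$, and the rest lies in
$(-\infty,-\sqrt\Delta]$. The same holds for $\widetilde J$, and on the
biregular tree $\spec(\widetilde X\widetilde X^T)$ is the stated interval
\cite{GM}. The claim follows on squaring.
\end{proof}

\subsection{Strong asymptotic freeness with no condition on the dimension.}
For random signs, the results of \cite{BBH,BrH} give the next statement when
the degree dominates a power of the logarithm of the number of vertices.
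For well chosen signs that condition is unnecessary.

\begin{corollary}
Fix $m\ge2$. For each $n$, let $A^{(n)}_1,\dots,A^{(n)}_m$ be the adjacency
matrices of edge-disjoint $d_n$-regular graphs on a common finite vertex set
of arbitrary size, with $d_n\to\infty$. There are signings such that, for
every noncommutative polynomial $P$,
$$\lim_{n\to\infty}\big\|P\big(d_n^{-1/2}A^{(n)}_{1,\sigma},\dots,
d_n^{-1/2}A^{(n)}_{m,\sigma}\big)\big\|=\|P(s_1,\dots,s_m)\|,$$
where $s_1,\dots,s_m$ is a standard free semicircular family.
\end{corollary}

\begin{proof}
Let $\alpha_0,\dots,\alpha_m$ be selfadjoint contractions of size $k$; as
before, we may take them real. On the union of the graphs, with
$\Delta=md_n$, consider
$$J=\sqrt{d_n}\,\alpha_0\otimes1+\sum_j\alpha_j\otimes A^{(n)}_j.$$
Take every $g_u(z)$ equal to the $k\times k$ Cauchy transform of
$\mathbf S=m^{-1/2}(\alpha_0\otimes1+\sum_j\alpha_j\otimes s_j)$. By the
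Dyson equation for $\mathbf S$, the left side of \eqref{sub} vanishes off
$\spec\mathbf S$. Propositions \ref{cert} and \ref{core} then give, for large
$n$, a signing with $\spec(vJ_\sigma)\subseteq\spec\mathbf S+[-2/K,2/K]$.

In Proposition \ref{core}, finitely many such pencils can be handled by one
signing, since their at most $\Delta^5$ rare families each can be passed to
Lemma \ref{lll} together. A diagonal argument gives signings for which the
asymptotic inclusion holds for all pencils with rational coefficients, and
hence for all pencils. The linearization theorem of \cite{HT} states that
these inclusions imply $\limsup\le$ in the assertion, for every $P$.

Along any free ultrafilter we thus obtain a unital $*$-homomorphism from
$C^*(s_1,\dots,s_m)$ to the ultraproduct of the matrix algebras. Since
$C^*(s_1,\dots,s_m)$ is simple \cite{Dy}, this map is isometric, and the
limit follows.
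\end{proof}

\end{document}
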